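# On the local density of states of crystals with defects at high energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The local density of states of a Schrödinger operator has a complete high-energy expansion if the smooth potential is periodic, and also if it has compact support. For the sum of two such potentials in dimension $d\ge2$, the question was left open by Galkowski, Parnovski, and Shterenberg. We prove that the expansion holds, uniformly in space. More generally, we treat crystals with strain fields, straight line defects, and commensurate interfaces, as well as several interacting particles in a crystal. The main estimate shows that a wave with wave number $k$ keeps its direction for longer than any power of $k$.

## 1. Introduction

The local density of states $N(\lambda;x)$ of the Schrödinger operator $H=-\Delta+V$ on $L^2(\mathbb R^d)$ is the value at $(x,x)$ of the kernel of the spectral projection $1_{(-\infty,\lambda]}(H)$. Throughout, $V$ is real and lies in $C_b^\infty$, i.e. it is bounded together with all its derivatives. We ask whether there is a complete asymptotic expansion
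$$
N(\lambda;x)\sim\sum_{j\ge0}A_j(x)\,\lambda^{d/2-j}\qquad\text{as }\lambda\to\infty. \tag{1.1}
$$

For compactly supported $V$, this was proved by Popov and Shubin [13] and by Vainberg [14] using the wave equation. Parnovski and Shterenberg [11] proved it for periodic and certain almost-periodic potentials by the method of gauge transforms, and conjectured it for all of $C_b^\infty$. For $d=1$, Galkowski [7] treated slowly modulated almost-periodic potentials, and Galkowski, Parnovski, and Shterenberg [8] treated all of $C_b^\infty$.

For $d\ge2$ the two methods have been hard to combine. The first uses that the operator is free near infinity, and the second that the potential has a discrete set of frequencies. This leaves two questions:

* Does (1.1) hold for the sum of a periodic and a compactly supported potential? This is stated as open in the introduction of [8], and we know of no later solution.
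* What happens if the defect of the crystal extends to infinity?

We answer the first question affirmatively in every dimension. In fact, (1.1) holds uniformly in $x\in\mathbb R^d$ whenever
$$
|V(x+a_i)-V(x)|\le \frac{C}{1+|x|}\qquad\text{for some basis }a_1,\dots,a_d\text{ of }\mathbb R^d. \tag{1.2}
$$
This is the simplest case of Theorem 4.1, which also allows for defects along finitely many subspaces. Near a line, for instance, the potential may be an arbitrary $C_b^\infty$ function. Examples are collected in Section 5.

The method comes from the analysis of the Darwin–Howie–Whelan equations of electron microscopy by Koprucki, Maltsi, and Mielke [10]. They control the spreading of wave vectors by exponentially weighted norms. They use energy conservation to discard wave vectors far from the Ewald sphere, and compare truncated systems by Duhamel's principle.

Taken separately, the first estimate is limited in time and the second gives only algebraic smallness. We insert the weight into the energy estimate and let it vanish near the Ewald sphere (Proposition 3.3). This leads to Theorem 3.6: there is $\delta>0$ such that for all $N$ and $m$
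$$
\big\|1_{\{|D-\xi_0|>k^{1-\delta}\}}\,e^{-itH}\,1_{\{|D-\xi_0|\le1\}}\big\|\le C_{N,m}k^{-m}\qquad\text{for }|\xi_0|=k\ge1,\ |t|\le k^N, \tag{1.3}
$$
where $D=-i\nabla$. Hence a fast wave does not return to its source within polynomial time, and a Tauberian argument gives (1.1).

Several further ingredients are known.

* The clustering of lattice points near a sphere (Lemma 3.5) is a version of a lemma used by Bourgain [3]; see [2] for general lattices.
* Exponential weights in stationary problems go back to Combes and Thomas [4].
* The description of defects by a family of subspaces is borrowed from many-body scattering theory [5].
* The expansion (4.3) is a form of the Agmon–Kannai formula [1, 9].

Apart from standard Fourier and functional analysis, the only result we use without proof is Esseen's inequality [6, 12]. We consider only the diagonal of the spectral projection, and make no claim for general potentials in $C_b^\infty$ when $d\ge2$.

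## 2. The model

### 2.1. Crystals with defects

Let $\mathcal X$ be a finite family of linear subspaces of $\mathbb R^d$ that contains $\{0\}$ and $\mathbb R^d$ and is closed under intersections. For $\{0\}\ne X\in\mathcal X$ we set
$$
\Sigma_X:=\bigcup\{\,Y\in\mathcal X : X\not\subset Y\,\}.
$$
The complement of $\Sigma_X$ has finitely many connected components.

**Definition 2.1 (Crystal with defects).** A real $V\in C_b^\infty(\mathbb R^d)$ is a *crystal with defects* if there is a family $\mathcal X$ with the following property. For every $X\in\mathcal X$ with $\dim X\ge2$ and every component $\Omega$ of $\mathbb R^d\setminus\Sigma_X$, there is a basis $(a_i)$ of $X$ such that
$$
|V(x+a_i)-V(x)|\le\frac{C}{1+\operatorname{dist}(x,\Sigma_X)}\qquad\text{for all }x\in\Omega\text{ and all }i. \tag{2.1}
$$

For $\mathcal X=\{\{0\},\mathbb R^d\}$ and $d\ge2$ this is (1.2). No periodicity is required along one-dimensional members of $\mathcal X$.

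### 2.2. Scales and truncated systems

Let $k$ be a large parameter. We fix $N\in\mathbb N$ and set
$$
T=k^N,\qquad \delta_n=10^{\,n-d-2},\qquad q=2d^2+7,\qquad b=k^{\delta_1/(q+3)} .
$$
All times satisfy $|t|\le T$. A number, vector, or operator is *negligible* if its norm is $O(k^{-m})$ for every $m$, uniformly in the times, points, and sets involved. Sums of polynomially many such terms are negligible. Constants may depend on $V$ and $N$, but not on $k$.

We write $H_0=|D|^2$ and $P_S=1_S(D)$. The closed $r$-neighborhood of a set $S$ is $S^r$, and $B(\xi,r)$ is a closed ball. A vector $\psi$ *has wave vectors in $S$* if $(1-P_S)\psi$ is negligible. It is *located in $\Omega$* if $(1-1_\Omega)\psi$ is negligible.

An operator $U$ has *reach $r$ at $\xi$* if $(1-P_{B(\xi,r)})UP_{B(\xi,1)}$ is negligible. If this holds at all points of a set $S$ of polynomial diameter, then $(1-P_{S^r})UP_S$ is negligible, as one sees by covering $S$ with unit balls. Hence reaches add up in products of polynomially many contractions.

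Fix an even $\zeta\in C_c^\infty((-2,2);[0,1])$ with $\zeta=1$ on $[-1,1]$. For a real function $U$ in a bounded subset of $C_b^\infty$, the function $U^\flat=\zeta(2|D|/b)U$ is real and satisfies
$$
\|U-U^\flat\|_\infty\text{ is negligible},\qquad \operatorname{supp}\widehat{U^\flat}\subset B(0,b). \tag{2.2}
$$
Thus multiplication by $U$ moves wave vectors by at most $b$.

We use two kinds of truncation. If $W$ is bounded and self-adjoint, $P=P_S$, and $\varphi=P\varphi$, then Duhamel's principle gives
$$
\big\|e^{-it(H_0+W)}\varphi-e^{-it(H_0+PWP)}\varphi\big\|\le(1+|t|\,\|W\|)\sup_{|s|\le|t|}\big\|(1-P)e^{-is(H_0+W)}\varphi\big\|. \tag{2.3}
$$

The second truncation is smooth. Let $\{0\}\neq X\in\mathcal X$ and write $\xi=\xi'+\xi''$ with $\xi'\in X$ and $\xi''\in X^\perp$. Assume
$$
k/C\le|\xi_0|\le Ck,\qquad|\xi_0''|\le K,\qquad1\le K\le r\le k/b .
$$
For a real $U$ in a bounded subset of $C_b^\infty$ we define
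$$
H_\chi=H_0+\chi(D)\,U\,\chi(D),\qquad \chi(\xi)=\zeta\big(|\xi'-\xi_0'|/r\big)\,\zeta\big(|\xi''-\xi_0''|/K\big). \tag{2.4}
$$
The function $\chi$ is supported in
$$
\mathcal K=\{\xi:\ |\xi'-\xi_0'|\le2r,\ |\xi''-\xi_0''|\le2K\}\subset B(\xi_0,3r).
$$
The operator $H_\chi$ commutes with $P_{\mathcal K}$ and equals $H_0$ on the range of $1-P_{\mathcal K}$.

## 3. Propagation estimates

We first collect the consequences of weighted norms. Then we confine the wave vectors for potentials that are nearly periodic on the whole space. Finally, we cut a crystal with defects into cells in which it is of this type.

### 3.1. Weighted norms

Let $w$ be a bounded self-adjoint operator. We say that $W$ has *$w$-range $\rho$* if $1_I(w)W1_{I'}(w)=0$ for all intervals with $\operatorname{dist}(I,I')>\rho$. The next lemma is an abstract form of the weighted estimate in [10].

**Lemma 3.1 (Weighted norms).** *There is an absolute constant $C_0$ such that, if $W$ has $w$-range $\rho$ and $0\le\gamma\le1/\rho$, then*
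$$
\|e^{\gamma w}We^{-\gamma w}-W\|\le C_0\gamma\rho\|W\|. \tag{3.1}
$$
*Let $U(t)$ be the propagator of a finite sum $\sum_jW_j(t)$ of strongly continuous self-adjoint families with $w$-ranges $\rho_j\le1/\gamma$ and norms at most $\alpha_j$. Then*
$$
\|e^{\gamma w}U(t)e^{-\gamma w}\|\le\exp\Big(C_0\gamma|t|\sum_j\rho_j\alpha_j\Big). \tag{3.2}
$$

*Proof.* Let $E_l=1_{[l\rho,(l+1)\rho)}(w)$ and $w_0=\sum_l l\rho E_l$. Then $W=\sum_{|p|\le2}W^{(p)}$, where $W^{(p)}=\sum_lE_{l+p}WE_l$ has norm at most $\|W\|$. Conjugation by $e^{\gamma w_0}$ multiplies $W^{(p)}$ by $e^{\gamma\rho p}$. Since $w-w_0$ commutes with $w_0$ and has norm at most $\rho$, we obtain (3.1).

By (3.1), the generator of $e^{\gamma w}U(t)e^{-\gamma w}$ differs from a self-adjoint one by at most $C_0\gamma\sum_j\rho_j\alpha_j$. Gronwall's inequality gives (3.2). ∎

If $w$ is a function of $D$, passing to the interaction picture shows that (3.2) also holds for $e^{-it(H_0+\sum_j W_j)}$. A weight depending on $x$ gives the following result.

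**Lemma 3.2 (Propagation along rays).** *Let $\varphi=P_{\mathcal K}\varphi$ have polynomially bounded norm and be located in $\Omega$. For $0\le t\le T$, the vector $e^{-itH_\chi}\varphi$ is located in*
$$
(\Omega+2t\xi_0)^{\ell},\qquad\text{where }\ell=b^2(rt+1/K).
$$

*Proof.* Choose a real $h\in C_c^\infty$ with $h(\eta)=|\eta|^2$ for $|\eta|\le3$. On the invariant range of $P_{\mathcal K}$, the operator $H_\chi$ coincides with
$$
2\xi_0\cdot D-|\xi_0|^2+r^2h\big((D-\xi_0)/r\big)+\chi U\chi .
$$
Cut off the convolution kernel of the third term at $|x|\le b/r$, and that of $\chi(D)$ at $|x|\le b/K$. This changes the operator negligibly, because both kernels are modulated dilations of fixed Schwartz functions.

For every 1-Lipschitz weight $w(x)$, the last two terms now have $w$-ranges $b/r$ and $2b/K$, and norms at most $Cr^2$ and $C$. This remains true after conjugation by the translations generated by $2\xi_0\cdot D$. In this moving frame we apply (3.2) with $w=\min\{\operatorname{dist}(x,\Omega),\ell\}$ and $\gamma=K/(2b)$. The part of the propagator leading from $\Omega$ to the complement of $\Omega^\ell$ has norm at most $\exp(C\gamma brt-\gamma\ell)\le e^{-b/2}$. ∎

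### 3.2. Confinement via the Ewald sphere

By a *chain* with steps at most $s$ we mean a finite sequence whose consecutive points have distance at most $s$.

**Proposition 3.3 (Confinement to clusters).** *Let $G\subset B(0,Ck)$. Let $W=P_GWP_G$ be self-adjoint with $\|W\|\le C$, and assume $P_SWP_{S'}=0$ whenever $\operatorname{dist}(S,S')>b$. Suppose that, for every $E\in\mathbb R$, each chain with steps at most $4b^2$ in*
$$
G_E=\{\xi\in G:\ \big||\xi|^2-E\big|\le b\}
$$
*has diameter at most $L$. Then $e^{-it(H_0+W)}$ has reach $L+6b^2$ at every point.*

*Proof.* It suffices to consider $A=H_0+W$ on the range of $P_G$. Fix a point $\xi_*$ and an integer $E$, and let $\Pi=1_{[E-1,E+1]}(A)$.

*Step 1. A weight that vanishes near the sphere.* Let $\mathcal C$ consist of $\xi_*$ and all points of $G_E$ that can be reached from $\xi_*$ through points of $G_E$ with steps at most $4b^2$. Then $\mathcal C\subset B(\xi_*,L+4b^2)$. On $G_E$, the function $u=\operatorname{dist}(\cdot,\mathcal C)$ is either $0$ or at least $4b^2$. Hence
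$$
w=b^{-1}\big(b^2-|u-2b^2|\big)_+
$$
vanishes on $G_E$. We regard $w$ as a function of $D$, so that $W$ has $w$-range $1$.

*Step 2. Weighted energy estimate.* Let $Q=P_{G\setminus G_E}$ and $M=\|e^w\Pi\|<\infty$. From $(H_0-E)\Pi=\Pi(A-E)\Pi-W\Pi$ we obtain
$$
Qe^w\Pi=Q(H_0-E)^{-1}\big[e^w\Pi\,(A-E)\Pi-(e^wWe^{-w})\,e^w\Pi\big].
$$
By (3.1), this operator has norm at most $CM/b$. Since $w=0$ on $G_E$, we have $M\le1+CM/b$. Thus $M\le2$ for large $k$.

*Step 3. Flux out of the cluster.* Let $F=P_{\{u\le2b^2\}}$ and $Z=\{|u-2b^2|\le2b\}$. Then $[A,F]=[W,F]P_Z$, and $w\ge b-2$ on $Z$. Step 2 gives $\|[A,F]\Pi\|\le Ce^{-b}$. Since $\Pi$ commutes with $A$, it follows that
$$
\|[e^{-itA},F]\,\Pi\|\le CTe^{-b}. \tag{3.3}
$$

*Step 4. Summation over energies.* Choose $g\in C_c^\infty((-1,1))$ with $\sum_{E\in\mathbb Z}g(\cdot-E)=1$. Estimate (3.2) with the weight $\min\{|\xi-\xi_*|/b,\,2b\}$ gives
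$$
\|(1-F)e^{-isA}P_{B(\xi_*,1)}\|\le e^{C|s|+1-2b}.
$$
We write $g(A-E)$ as a Fourier integral. For $|s|\le b/C$ we use the last bound, and otherwise the rapid decay of $\hat g$. This shows that $(1-F)g(A-E)P_{B(\xi_*,1)}$ is negligible.

By (3.3), the same is true for $(1-F)e^{-itA}g(A-E)P_{B(\xi_*,1)}$. Now $\{u\le2b^2\}\subset B(\xi_*,L+6b^2)$, and only $O(k^2)$ values of $E$ contribute. Summing over them proves the claim. ∎

### 3.3. Nearly periodic potentials

**Proposition 3.4 (Nearly periodic potentials).** *Consider $H_\chi$ from (2.4) and let $1\le R\le k^{N+3}$. Assume that either $\dim X=1$, or*
$$
\|U(\cdot+a_i)-U\|_\infty\le C/R\qquad\text{for a fixed basis }(a_i)\text{ of }X. \tag{3.4}
$$
*Then $e^{-itH_\chi}$ has reach $b^q(K+k|t|/R)$ at every point.*

*Proof.* By (2.2) we may replace $U$ by $U^\flat$, which preserves (3.4). We work on the range of $P_{\mathcal K}$, where $|\xi''|\le3K$ and $|\xi'|$ is comparable to $k$.

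If $\dim X=1$, we apply Proposition 3.3 with $G=\mathcal K$. Along a chain in $G_E$, the sign of $\xi'$ is constant and $||\xi'|^2-E|\le b+9K^2$. Hence the chain has diameter at most $CK$, and the claim follows.

Now assume (3.4). Let $n=\dim X$, let $\Lambda$ be the lattice generated by $(a_i)$, and let $\Lambda^*=\{g\in X: g\cdot\Lambda\subset2\pi\mathbb Z\}$. We set
$$
\rho=K/k,\qquad\rho_j=2^{-j}\rho/b,\qquad t_0=\rho_0R .
$$

*Step 1. Decomposition of the potential.* Consider the Fourier multipliers $M_j$ with symbols $\sum_{g\in\Lambda^*}\zeta(2|\xi'-g|/\rho_j)$. By Poisson's summation formula,
$$
M_jU=\sum_{a\in\Lambda}c_j(a)\,U(\cdot+a),\qquad c_j(a)=\rho_j^n\phi(\rho_ja),
$$
where $\phi$ is a fixed real Schwartz function. For large $k$ we have $\sum c_j(a)=1$, $\sum|c_j(a)|\le C$, and $\sum|a||c_j(a)|\le C/\rho_j$. Thus (3.4) yields
$$
\|M_jU-U\|_\infty\le C/(\rho_jR). \tag{3.5}
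$$

Let $j_*=O(\log k)$ be the first index with $\rho_{j_*}\le1/R$. Set $W_j=(M_j-M_{j+1})U$ for $j<j_*$, and $W_{j_*}=M_{j_*}U$. Then
$$
M_0U=\sum_{j\le j_*}W_j,\qquad\sum_{j\le j_*}\rho_j\|W_j\|_\infty\le \frac{C\log k}{R},
$$
and $\widehat{W_j}$ is supported in $\{|\xi|\le b,\ \operatorname{dist}(\xi',\Lambda^*)\le\rho_j\}$. Let $H_1=H_0+\chi(M_0U)\chi$.

*Step 2. Approximate conservation of the quasimomentum.* For $\eta\in X$ let $w(\xi)=\operatorname{dist}(\xi'-\eta,\Lambda^*)$. The operator $\chi W_j\chi$ has $w$-range $\rho_j$. Hence (3.2) with $\gamma=1/\rho_0$ gives
$$
\|P_{\{w>\rho\}}e^{-itH_1}P_{\{w\le\rho/2\}}\|\le e^{C\log k-b/2}\qquad\text{for }|t|\le t_0 .
$$
Polynomially many sets of the form $\{w\le\rho/2\}$ cover $\mathbb R^d$. For data in one of them, (2.3) allows us to truncate $H_1$ to $G=\mathcal K\cap\{w\le\rho\}$.

*Step 3. Reach of $H_1$.* Let $(\xi_i)$ be a chain in $G_E$ with steps at most $4b^2$. Choose $p_i\in\eta+\Lambda^*$ with $|p_i-\xi_i'|\le\rho$. With $s=6b^2$ we have $|p_{i+1}-p_i|\le s$ and
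$$
\big||p_{i+1}|^2-|p_i|^2\big|\le2b+24Kb^2+Ck\rho\le Ks^2 .
$$
By Lemma 3.5 below, $(p_i)$ has diameter at most $CKb^{2d^2+4}$, and hence so does $(\xi_i)$. Proposition 3.3 shows that $e^{-itH_1}$ has reach $CKb^{2d^2+4}$ for $|t|\le t_0$.

*Step 4. The remaining part of the potential.* By (3.5) we have $t_0\|H_\chi-H_1\|\le C$. For $|t|\le t_0$, the term of order $l$ in the Dyson series of $e^{-itH_\chi}$ around $H_1$ therefore has norm at most $C^l/l!$. The sum of the terms with $l>b$ is negligible.

Every other term contains at most $b+1$ propagators of $H_1$, and at most $b$ factors that move wave vectors by at most $b$. So $e^{-itH_\chi}$ has reach $CKb^{2d^2+5}$ for $|t|\le t_0$. A general time interval splits into at most $1+bk|t|/(KR)$ intervals of length at most $t_0$. Adding the reaches gives the result. ∎

Step 3 used the following geometric fact.

**Lemma 3.5 (Chains in a lattice).** *Let $\Gamma$ be a lattice in an $n$-dimensional Euclidean space, $s\ge1$, and $L\ge s^2$. Let $(p_i)$ be a chain in a translate of $\Gamma$ with steps at most $s$ and $\big||p_{i+1}|^2-|p_i|^2\big|\le L$. Then its diameter is at most $C_\Gamma s^{n^2}L$.*

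*Proof.* The steps $g_i=p_{i+1}-p_i$ satisfy $|g_i\cdot p_i|\le L$. Let $D_m$ be the supremum of the diameters of such chains whose steps span a space of dimension at most $m$. Then $D_0=0$.

Suppose the steps span a space $M$ of dimension $m\ge1$, and fix an index $i$. Enlarge the index interval $\{i\}$ one index at a time, until its steps span $M$. The resulting subchain has diameter at most $D_{m-1}+s$. So there are $m$ linearly independent steps $g$ with
$$
|g\cdot p_i|\le L+s(D_{m-1}+s).
$$
Their wedge product is a nonzero element of the lattice $\bigwedge^m\Gamma$, so its length is bounded below. The vectors of their dual basis in $M$ therefore have length at most $Cs^{m-1}$. Hence the orthogonal projection of $p_i$ onto $M$ has length at most $Cs^m(L+D_{m-1})$.

All differences $p_i-p_j$ lie in $M$. We conclude that $D_m\le Cs^m(L+D_{m-1})$, and the claim follows by induction. ∎

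### 3.4. Passage through the defects

**Theorem 3.6 (Stability of the direction).** *Let $V$ be a crystal with defects. For $|t|\le T$, the operator $e^{-itH}$ has reach $k^{1-2\delta_1}$ at every $\xi_0$ with $k/5\le|\xi_0|\le5k$.*

*Proof.* Let $Z_n$ be the union of the members of $\mathcal X$ of dimension less than $n$. We prove the following statement by downward induction on $n$.

$(\mathrm S_n)$ *For $|t|\le T$, the operator $e^{-itH}$ has reach $k^{1-2\delta_n}$ at every $\xi_0$ with $k/(n+4)\le|\xi_0|\le(n+4)k$ and $\operatorname{dist}(\xi_0,Z_n)\ge k^{1-\delta_n}$.*

Statement $(\mathrm S_{d+1})$ is empty, and $(\mathrm S_1)$ is the theorem. Assume $(\mathrm S_{n+1})$ and let $\xi_0$ be as in $(\mathrm S_n)$. Complex conjugation replaces $(\xi_0,t)$ by $(-\xi_0,-t)$, so we may take $t\ge0$. With $\delta=\delta_n\le1/100$ we set
$$
K_0=k^{1-10\delta},\qquad K=bK_0,\qquad r_1=k^{1-3\delta},\qquad r=k^{1-2\delta}.
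$$

*Step 1. Choice of the subspace.* If $\operatorname{dist}(\xi_0,Z_{n+1})\ge K_0$, then $(\mathrm S_{n+1})$ gives the claim. Otherwise there is $X\in\mathcal X$, necessarily of dimension $n$, with $|\xi_0''|=\operatorname{dist}(\xi_0,X)<K_0$.

Let $\mathcal Y=\{Y\in\mathcal X:X\not\subset Y\}$ and $p=\#\mathcal Y\ge1$. For $Y\in\mathcal Y$ we have $X\cap Y\subset Z_n$, and
$$
\operatorname{dist}(\xi_0,X\cap Y)\le C\big(\operatorname{dist}(\xi_0,X)+\operatorname{dist}(\xi_0,Y)\big).
$$
Therefore
$$
v_Y:=\operatorname{dist}(\xi_0,Y)\ge ck^{1-\delta}. \tag{3.6}
$$
Let $e_Y\perp Y$ be the unit vector with $e_Y\cdot\xi_0=v_Y$. Then $|e_Y\cdot x|\le\operatorname{dist}(x,Y)$.

*Step 2. The component orthogonal to $X$.* For $1\le i\le C\log k$ we define
$$
\begin{aligned}
\mathcal P_i&=\{\xi:\ |\xi'-\xi_0'|\le ir_1,\ |\xi''-\xi_0''|\le10iK_0\},\\
\mathcal O_i&=\{\xi\in B(\xi_0,4r):\ |\xi''-\xi_0''|\ge(10i+3)K_0\}.
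\end{aligned}
$$
For large $k$ we have $\mathcal P_i\subset B(\xi_0,r/4)$ and $(10i+3)K_0\le K-b$. In particular, the cut-off $\chi$ from (2.4) equals $1$ on $\mathcal P_i^b$.

By (3.6), every point of $\mathcal O_i$ has distance at least $K_0$ from $Z_{n+1}$. So $(\mathrm S_{n+1})$ gives $e^{isH}$ the reach $K_0$ on $\mathcal O_i$. Since $\operatorname{dist}(\mathcal O_i,\mathcal P_i^b)>K_0$, taking adjoints shows that
$$
P_{\mathcal O_i}\,e^{-isH}P_{\mathcal P_i^b}\quad\text{is negligible.} \tag{3.7}
$$

*Step 3. Decomposition of space into cells.* Let
$$
\sigma=\frac1{100p},\qquad z(y)=\sigma^{-1}\operatorname{arsinh}(\sigma y),\qquad z_Y(x)=z(e_Y\cdot x),\qquad\ell_j=\cosh(\sigma j).
$$
Note that $z'=1/\cosh(\sigma z)$. Let $J=O(\log k)$ be the first positive integer with $\ell_J\ge k^{N+2}$.

Choose $0\le\vartheta\in C_c^\infty((-1,1))$ with $\sum_{j\in\mathbb Z}\vartheta(\cdot-j)=1$. Put $\vartheta_j=\vartheta(\cdot-j)$ for $|j|<J$, and $\vartheta_{\pm J}=\sum_{\pm j\ge J}\vartheta(\cdot-j)$. The functions
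$$
\omega_{\mathbf j}=\prod_{Y\in\mathcal Y}\vartheta_{j_Y}(z_Y),\qquad\mathbf j\in\{-J,\dots,J\}^{\mathcal Y},
$$
form a partition of unity that is bounded in $C_b^\infty$. To a cell $\mathbf j$ we assign a size, a time, and a level:
$$
R=\min_Y\ell_{j_Y},\qquad\tau=\min_Y\frac{2p\,\ell_{j_Y}}{v_Y},\qquad i(\mathbf j)=1+\sum_Y(j_Y+J).
$$
By (3.6), $k\tau/R\le Ck^\delta$.

Call $\mathbf j'$ a *neighbor* of $\mathbf j$ if $|j_Y'-j_Y|\le6p$ for all $Y$. Let $\widetilde\omega$ be the sum of $\omega_{\mathbf j'}$ over all neighbors, and let $U=\widetilde\omega V$.

We claim that $U$ satisfies (3.4) if $n\ge2$, with one of the finitely many bases from Definition 2.1. For bounded $R$ this is trivial. In general, $\widetilde\omega$ is supported in an intersection of slabs and half-spaces on which $\cosh(\sigma z_Y)\ge c\,\ell_{j_Y}$ for all $Y$. Hence $|\nabla\widetilde\omega|\le C/R$. For large $R$, this convex set has distance at least $cR$ from $\Sigma_X$, so it lies in one component of $\mathbb R^d\setminus\Sigma_X$. Now (2.1) gives
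$$
|U(x+a_i)-U(x)|\le\widetilde\omega(x)\,|V(x+a_i)-V(x)|+C/R\le C/R .
$$

*Step 4. The truncated evolution in one cell.* Fix $\mathbf j$, let $i=i(\mathbf j)$, and let $\|f\|\le1$. By (2.2), the vector $\varphi_0=P_{\mathcal P_i^b}\,\omega_{\mathbf j}P_{\mathcal P_i}f$ differs negligibly from $\omega_{\mathbf j}P_{\mathcal P_i}f$. For $0\le s\le\min\{\tau,T\}$ consider $\varphi(s)=e^{-isH_\chi}\varphi_0$, with $U$ from Step 3.

By Proposition 3.4, the reach of this evolution is at most $b^q(K+Ck^\delta)=o(r_1)$. Thus
$$
\varphi(s)\text{ has wave vectors in }\mathcal K\cap\{|\xi'-\xi_0'|\le(i+1)r_1\}. \tag{3.8}
$$

By Lemma 3.2, $\varphi(s)$ is located in the set of points $x+2s\xi_0+y$ with $x\in\operatorname{supp}\omega_{\mathbf j}$ and $|y|\le b^2(rs+1/K)$. Since $b^2r=o(v_Y)$ and $b^2=o(K)$, this displacement changes $e_Y\cdot x$ by
$$
(2+o(1))\,v_Ys+o(1).
$$
For $|z-j_Y|\le7p$, the ratio $\cosh(\sigma z)/\ell_{j_Y}$ lies between $e^{-0.07}$ and $e^{0.07}$. Hence $z_Y$ changes by an amount in $[-1,5p]$. This also holds for $j_Y=\pm J$, where the displacement is $O(kT)=o(\ell_J)$. So only cells with
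$$
j_Y-2\le j_Y'\le j_Y+5p+1\qquad\text{for all }Y \tag{3.9}
$$
are met. In particular, $(U-V)\varphi(s)$ is negligible.

Suppose that $s=\tau<T$, and let $Y$ realize the minimum in the definition of $\tau$. Then $\ell_{j_Y}\le CkT$, so $|j_Y|\le J-10p$. The coordinate $z_Y$ has increased by at least $3p$, and thus $j_Y'\ge j_Y+3p-1$. Together with (3.9), this shows that every cell met at time $\tau$ is a neighbor with
$$
i(\mathbf j')\ge i(\mathbf j)+3p-1-2(p-1)>i(\mathbf j). \tag{3.10}
$$

*Step 5. Comparison with the true evolution.* Let $\psi(s)=e^{-isH}\varphi_0$. Then
$$
\Big|\frac{d}{ds}\langle\varphi,\psi\rangle\Big|=\big|\big\langle(U-V)\varphi+(\chi-1)U\varphi+\chi U(\chi-1)\varphi,\ \psi\big\rangle\big| .
$$
The first term is negligible by Step 4. By (3.8) and (2.2), the other two have wave vectors in
$$
B(\xi_0,4r)\cap\{|\xi''-\xi_0''|\ge K-b\}\subset\mathcal O_i,
$$
where $\psi(s)$ is negligible by (3.7). Hence $\|\psi-\varphi\|^2=2\|\varphi_0\|^2-2\operatorname{Re}\langle\varphi,\psi\rangle$ is negligible.

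The conclusions of Step 4 therefore hold for $\psi(s)$. Combining (3.7) and (3.8), we see that $\psi(s)$ has wave vectors in $\mathcal P_{i+1}$.

*Step 6. Summation over cells.* Define
$$
\eta(\mathbf j)=\sup_{0\le t\le T}\big\|(1-P_{B(\xi_0,r)})\,e^{-itH}\omega_{\mathbf j}P_{\mathcal P_{i(\mathbf j)}}\big\| .
$$
For $t\le\tau$, the norm is negligible by Step 5. If $\tau<T$, then up to a negligible error
$$
\psi(\tau)=\sum_{\mathbf j'}\omega_{\mathbf j'}P_{\mathcal P_{i(\mathbf j')}}\psi(\tau),
$$
where the sum runs over the neighbors satisfying (3.10). Hence, for every $m$,
$$
\eta(\mathbf j)\le C_mk^{-m}+\sum_{\mathbf j'}\eta(\mathbf j').
$$
The sum has at most $(12p+1)^p$ terms, all of higher level, and there are $2pJ+1=O(\log k)$ levels. Thus $\eta(\mathbf j)\le C_mk^{C-m}$, with $C$ independent of $m$, so $\eta(\mathbf j)$ is negligible. Since $B(\xi_0,1)\subset\mathcal P_1$, summing over the $(2J+1)^p$ cells proves $(\mathrm S_n)$. ∎

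## 4. The asymptotic expansion

**Theorem 4.1 (Complete expansion).** *Let $V$ be a crystal with defects in $\mathbb R^d$. For every $n\in\mathbb N$ there is $C_n$ such that*
$$
\Big|N(\lambda;x)-\sum_{j<n}A_j(x)\lambda^{d/2-j}\Big|\le C_n\lambda^{d/2-n}\qquad\text{for all }x\in\mathbb R^d,\ \lambda\ge1. \tag{4.1}
$$
*The coefficients $A_j(x)$ are universal polynomials in $V(x)$ and the derivatives of $V$ at $x$. In particular, $A_0=(2\pi)^{-d}|B(0,1)|$ and $A_1=-\frac d2A_0V$.*

The proof is given in Section 4.3. Since the norms of $H^{2l}$ and of the domain of $H^l$ are equivalent, $1_I(H)\delta_x$ lies in $L^2$ for bounded $I$. We set $\mu_x(I)=\|1_I(H)\delta_x\|^2$, so that $N(\lambda;x)=\mu_x((-\infty,\lambda])$. All estimates below are uniform in $x$.

### 4.1. Absence of returns

**Proposition 4.2 (No return).** *Let $\beta\in C_c^\infty(\{1/4<|\xi|<4\})$ and $f=\beta(D/k)\delta_x$. Then $\langle f,e^{-itH}f\rangle$ is negligible for $\frac12k^{-3/2}\le|t|\le T$.*

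*Proof.* We may assume $t>0$. Let $\kappa=k^{1-2\delta_1}$. A smooth partition of unity on the scale $\kappa$ splits $f$ into polynomially many pieces $f_l$ with $\operatorname{supp}\hat f_l\subset B(\xi_l,\kappa)$ and $k/5\le|\xi_l|\le5k$. Each $f_l$, and hence $f$, is located in $B(x,b/\kappa)$.

By Theorem 3.6, $e^{-isH}f_l$ has wave vectors in $B(\xi_l,2\kappa)$. Consider (2.4) with $X=\mathbb R^d$, $\xi_0=\xi_l$, $r=K=4\kappa$, and $U=V$. By (2.2), $(H-H_\chi)e^{-isH}f_l$ is negligible. Duhamel's principle and Lemma 3.2 show that $e^{-itH}f_l$ is located in
$$
B\big(x+2t\xi_l,\ Cb^2(\kappa t+1/\kappa)\big).
$$
For $t\ge\frac12k^{-3/2}$, both this radius and $b/\kappa$ are $o(kt)$. So this ball does not meet $B(x,b/\kappa)$. ∎

### 4.2. Smooth averages

The results of this subsection hold for all real $V\in C_b^\infty$. Define
$$
L_0=1,\qquad L_{m+1}=HL_m-L_mH_0=[H_0,L_m]+VL_m . \tag{4.2}
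$$
For $m\ge1$, $L_m$ is a differential operator of order at most $m-1$. Its coefficients are polynomials in $V$ and its derivatives. We denote its symbol by $L_m(x,\xi)$.

For a Schwartz function $f$, the $m$-th derivative of $s\mapsto e^{-isH}e^{-i(t-s)H_0}f$ is $(-i)^me^{-isH}L_me^{-i(t-s)H_0}f$. Conservation of the energy norms shows that $e^{-isH}$ is bounded on $H^{2d}$, uniformly in $s$. We apply Taylor's formula between $s=0$ and $s=t$, and integrate against $\check g$, where $g(\lambda)=\int\check g(t)e^{-it\lambda}dt$. This gives
$$
\Big\|g(H)f-\sum_{m<M}\frac1{m!}L_m\,g^{(m)}(H_0)f\Big\|_{H^{2d}}\le C_M\|f\|_{H^{M+2d}}\int|t|^M|\check g(t)|\,dt . \tag{4.3}
$$

**Lemma 4.3 (Energy and wave number).** *Let $I$ be a compact interval, and let $\beta\in C_c^\infty(\mathbb R^d)$ equal $1$ near $\{\xi:|\xi|^2\in I\}$. Then $1_I(H/k^2)\big(1-\beta(D/k)\big)\delta_x$ is negligible.*

*Proof.* Let $g\in C_c^\infty(\mathbb R)$ and $h\in C_c^\infty(\mathbb R^d)$ satisfy $|\xi|^2\notin\operatorname{supp}g$ on $\operatorname{supp}h$. Then all terms of the sum in (4.3) vanish after rescaling, and for $\kappa\ge1$ we get
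$$
\|g(H/\kappa^2)\,h(D/\kappa)\delta_x\|\le C_M\kappa^{3d-M}. \tag{4.4}
$$
Take $\beta_0\in C_c^\infty$ equal to $1$ on a large ball, put $h(\xi)=\beta_0(\xi/2)-\beta_0(\xi)$, and write
$$
1-\beta=(\beta_0-\beta)+\sum_{j\ge0}h(2^{-j}\cdot).
$$
For the first term we use (4.4) with $\kappa=k$ and a function $g$ that equals $1$ on $I$ and is supported near $I$. For the $j$-th term we use $\kappa=2^jk$ and a fixed $g$ that equals $1$ on the convex hull of $I\cup\{0\}$. Summing over $j$ gives the claim. ∎

In particular, $N(2k^2;x)\le Ck^d$. We now introduce the distribution
$$
N_M(\lambda)=\sum_{m<M}\frac{(-1)^m}{m!}\,\partial_\lambda^m\,(2\pi)^{-d}\!\int_{|\xi|^2\le\lambda}L_m(x,\xi)\,d\xi ,
$$
which vanishes for $\lambda<0$. For $\lambda>0$, the part of $L_m$ of degree $2l$ contributes a multiple of $\lambda^{d/2-j}$ with $j=m-l$, and the odd parts contribute nothing. For $m\ge1$ we have $2l\le m-1$, that is, $m\le2j-1$. So the coefficient $A_j(x)$ of $\lambda^{d/2-j}$ does not depend on $M$ once $M\ge2j$, and
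$$
N_M(\lambda)=\sum_{j\le M/2}A_j(x)\lambda^{d/2-j}+O(\lambda^{(d-M)/2})\qquad\text{for }\lambda\ge1. \tag{4.5}
$$
The terms $L_0=1$ and $L_1=V$ give the stated values of $A_0$ and $A_1$.

**Lemma 4.4 (Smooth averages).** *Let $g\in C_c^\infty((-k^2,2k^2))$ satisfy $|g|\le1$ and $\int|t|^M|\check g|\,dt\le C_Mk^{-3M/2}$. Then*
$$
\int g\,d\mu_x=\langle N_M',g\rangle+O(k^{3d-M/2}).
$$

*Proof.* Let $f=\beta(D/k)\delta_x$ with $\beta=1$ on $B(0,2)$. By Lemma 4.3, the left-hand side equals $(g(H)f)(x)$ up to a negligible error. Now use (4.3), the bound $\|f\|_{H^{M+2d}}\le Ck^{M+3d}$, and the embedding $H^{2d}\subset C_b$. The value of $L_mg^{(m)}(H_0)f$ at $x$ is $(2\pi)^{-d}\int L_m(x,\xi)g^{(m)}(|\xi|^2)\,d\xi$. With the factors $1/m!$, these terms add up to $\langle N_M',g\rangle$. ∎

### 4.3. Removing the smoothing

We use Esseen's inequality in the following form [12, Ch. V]. Let $F$ be bounded and nondecreasing. Let $G$ be of bounded variation with bounded derivative, and assume $F(\pm\infty)=G(\pm\infty)$. Then, with an absolute constant $C$, for every $T_0>0$,
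$$
\sup|F-G|\le C\int_{-T_0}^{T_0}\frac{|\widehat{dF}(t)-\widehat{dG}(t)|}{|t|}\,dt+\frac{C\sup|G'|}{T_0}. \tag{4.6}
$$

*Proof of Theorem 4.1.* Fix $M>10d$ and take $T=k^{M+1}$ in Section 2.2.

*Step 1. Splitting the energy range.* Choose $\theta\in C_c^\infty((\frac12,2);[0,1])$ with $\theta=1$ near $1$, and $\theta_0\in C_c^\infty((-1,1);[0,1])$ with $\theta_0+\theta=1$ on $[-\frac12,1]$. Define the measures
$$
\nu=\theta(\lambda/k^2)\,\mu_x,\qquad\nu_M=\theta(\lambda/k^2)\,N_M'(\lambda)\,d\lambda .
$$
For large $k$, Lemma 4.4 with $g=\theta_0(\cdot/k^2)$ yields
$$
N(k^2;x)-N_M(k^2)=(\nu-\nu_M)\big((-\infty,k^2]\big)+O(k^{3d-M/2}). \tag{4.7}
$$

*Step 2. Fourier transforms.* We claim that
$$
|\hat\nu(t)-\hat\nu_M(t)|\le Ck^{3d-M/2}\qquad\text{for }|t|\le k^M. \tag{4.8}
$$
For $|t|\le k^{-3/2}$, this is Lemma 4.4 with $g(\lambda)=\theta(\lambda/k^2)e^{-it\lambda}$.

For larger $|t|$, integration by parts shows that $\hat\nu_M(t)$ is negligible. Let $f$ be as in Proposition 4.2, with $\beta=1$ on $\{\frac12\le|\xi|\le2\}$. By Lemma 4.3, up to a negligible error,
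$$
\hat\nu(t)=\int\check\theta(s)\,\big\langle f,e^{-i(t+s/k^2)H}f\big\rangle\,ds .
$$
The range $|s|\le\frac12k^{1/2}$ is negligible by Proposition 4.2. The rest is negligible by the decay of $\check\theta$. This proves (4.8).

*Step 3. Conclusion.* The mass of $\nu_M$ is comparable to $k^d$. Multiplying $\nu_M$ by a factor $1+O(k^{2d-M/2})$, we make the two masses equal without affecting (4.7) and (4.8). Then also $|\hat\nu(t)-\hat\nu_M(t)|\le Ck^{d+2}|t|$. The density of $\nu_M$ is $O(k^{d-2})$, so (4.6) with $T_0=k^M$ gives
$$
|N(k^2;x)-N_M(k^2)|\le Ck^{3d-M/2}\log k .
$$
Since $M$ is arbitrary, (4.5) yields (4.1) for large $\lambda$. For bounded $\lambda$, it follows from the uniform boundedness of $N(\lambda;x)$ and $A_j(x)$. ∎

## 5. Special geometries

In this section all potentials are real and belong to $C_b^\infty$.

### 5.1. Localized defects

**Corollary 5.1 (Periodic potential with a localized defect).** *Let $V=V_{\rm per}+W$ on $\mathbb R^d$, where $V_{\rm per}$ is periodic and $|W(x)|\le C/(1+|x|)$. Then (4.1) holds. If $W$ has compact support, the local densities of states of $V$ and $V_{\rm per}$ differ by $O(\lambda^{-\infty})$, uniformly for $x\notin\operatorname{supp}W$.*

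*Proof.* Both potentials satisfy (1.2), and their coefficients $A_j$ agree outside $\operatorname{supp}W$. ∎

This answers the question in [8]. Condition (1.2) also holds for a strained crystal $V_{\rm per}(x-u(x))$ with $|\nabla u(x)|\le C/(1+|x|)$. It holds as well for a modulated crystal $U(x,x)$, where $U(x,y)$ is periodic in $y$ and $|\nabla_xU|\le C/(1+|x|)$.

### 5.2. Line defects and interfaces

Let $\mathcal X$ consist of $\{0\}$, $\mathbb R^d$, and finitely many lines. Then (2.1) asks only that the deviation from periodicity decays like the inverse distance to the lines. For $d=3$ this covers straight dislocations with their elastic strain fields and arbitrary smooth cores. For $d=2$ it covers polycrystals with finitely many straight grain boundaries, where the lattices of the grains may be unrelated.

Next let $d=3$ and $\mathcal X=\{\{0\},X,\mathbb R^3\}$ with a plane $X$. Definition 2.1 is satisfied if $V$ is periodic along $X$ and agrees with a periodic potential on each side of a slab around $X$. A compactly supported perturbation may be added. This includes half-crystals, stacking faults, and a crystalline film with an embedded quantum dot, which is the specimen that motivates [10]. Incommensurate interfaces in $d\ge3$ are not covered.

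For $d=1$, Definition 2.1 imposes no condition. Theorem 4.1 then gives another proof of the diagonal expansion in [8, Theorem 1.1].

### 5.3. Interacting particles

**Corollary 5.2 (Several particles in a crystal).** *Let $V_{\rm per}$ be periodic on $\mathbb R^n$, and let $|\nabla w_{ij}(y)|\le C/(1+|y|)$. Then (4.1) holds on $\mathbb R^{nl}$ for*
$$
V(x_1,\dots,x_l)=\sum_iV_{\rm per}(x_i)+\sum_{i<j}w_{ij}(x_i-x_j).
$$

*Proof.* Let $\mathcal X$ consist of $\{0\}$, $\mathbb R^{nl}$, and all intersections of the subspaces $X_{ij}=\{x_i=x_j\}$. If $\Lambda$ is the period lattice, then $\Lambda^l\cap X$ spans $X$ for every $X\in\mathcal X$. Translation by $a\in\Lambda^l\cap X$ changes only the terms $w_{ij}$ with $X\not\subset X_{ij}$. Each of them changes by at most
$$
\frac{C_a}{1+|x_i-x_j|}\le\frac{C_a}{1+\operatorname{dist}(x,\Sigma_X)} .
$$
Hence $V$ is a crystal with defects. ∎

## References

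[1] S. Agmon and Y. Kannai, *On the asymptotic behavior of spectral functions and resolvent kernels of elliptic operators*, Israel J. Math. 5 (1967).

[2] M. Berti and A. Maspero, *Long time dynamics of Schrödinger and wave equations on flat tori*, J. Differential Equations 267 (2019).

[3] J. Bourgain, *On growth of Sobolev norms in linear Schrödinger equations with smooth time dependent potential*, J. Anal. Math. 77 (1999).

[4] J.-M. Combes and L. Thomas, *Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators*, Comm. Math. Phys. 34 (1973).

[5] J. Dereziński and C. Gérard, *Scattering Theory of Classical and Quantum N-Particle Systems*, Springer, 1997.

[6] C.-G. Esseen, *Fourier analysis of distribution functions*, Acta Math. 77 (1945).

[7] J. Galkowski, *Complete asymptotic expansions of the spectral function for symbolic perturbations of almost periodic Schrödinger operators in dimension one*, J. Spectr. Theory 12 (2022); arXiv:2011.09245.

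[8] J. Galkowski, L. Parnovski, and R. Shterenberg, *Classical wave methods and modern gauge transforms: spectral asymptotics in the one dimensional case*, Geom. Funct. Anal. 33 (2023); arXiv:2207.08245.

[9] M. Hitrik and I. Polterovich, *Regularized traces and Taylor expansions for the heat semigroup*, J. London Math. Soc. 68 (2003).

[10] T. Koprucki, A. Maltsi, and A. Mielke, *On the Darwin–Howie–Whelan equations for the scattering of fast electrons described by the Schrödinger equation*, SIAM J. Appl. Math. 81 (2021); arXiv:2012.11499.

[11] L. Parnovski and R. Shterenberg, *Complete asymptotic expansion of the spectral function of multidimensional almost-periodic Schrödinger operators*, Duke Math. J. 165 (2016); arXiv:1401.0769.

[12] V. V. Petrov, *Sums of Independent Random Variables*, Springer, 1975.

[13] G. S. Popov and M. A. Shubin, *Asymptotic expansion of the spectral function for second-order elliptic operators in $\mathbb R^n$*, Funct. Anal. Appl. 17 (1983).

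[14] B. R. Vainberg, *Complete asymptotic expansion of the spectral function of second-order elliptic operators in $\mathbb R^n$*, Mat. Sb. 123 (1984).
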